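\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fr}{Fr}
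\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hilb}{Hilb}

\title[One-cycles on products of curves]{Finite generation of one-cycles on products of curves and vanishing of Somekawa $K$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chow group of one-cycles on a product of any number of smooth projective curves over a finite field is finitely generated. This follows from a theorem of the hypercube: a one-cycle on a product of four smooth projective varieties over a finite field is rationally equivalent to zero as soon as its four projections to the triple products are. The coefficients are integers and no prime is inverted. As a consequence, the Somekawa $K$-group of three or more constant abelian varieties over a global function field vanishes.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a finite field of characteristic $p$ and let $X$ be a smooth projective variety over $k$. The motivic form of Bass's conjecture predicts that the Chow groups of $X$ are finitely generated. For one-cycles this contains a Mordell--Weil problem, because for a curve $D$ with function field $F$ the group $CH_0(X_F)$ is a quotient of $CH_1(D\times X)$.

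When $X$ is a product of curves, $CH_0(X_F)$ is built from the Somekawa $K$-groups of their Jacobians \cite{Som,RS}. E.~Gazaki \cite{Gaz} showed that such $K$-groups also measure the failure of exactness of the local symbol complex of a reciprocity functor. The basic question about these groups over a global field is whether they are finitely generated, and when they vanish.

C.~Soul\'e \cite{Sou} proved that for a product of curves $CH_1(X)$ is finitely generated up to a group of finite exponent (see also \cite{Kahn}). With at most three factors this group is finite, by the theorem of Colliot-Th\'el\`ene, Sansuc and Soul\'e on torsion in codimension two \cite{CTSS}. With four or more factors, one-cycles have codimension at least three and that theorem does not apply. In Section 4 we prove the following two theorems.

\begin{thm}\label{cube}
Let $X_1,\dots,X_4$ be smooth projective geometrically connected varieties over $k$. If a class $z\in CH_1(X_1\times\dots\times X_4)$ has zero push-forward to each of the four products of three factors, then $z=0$.
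\end{thm}

\begin{thm}\label{fg}
Let $X$ be a product of smooth projective geometrically connected curves over $k$. Then $CH_1(X)$ is finitely generated. So is $CH_0(X_F)$, for every function field $F$ in one variable over $k$.
\end{thm}

Theorem \ref{cube} implies that the fourth modified diagonal \cite{GS} of every curve over a finite field is zero with integer coefficients. It also has the following consequence.

\begin{cor}\label{som}
Let $F$ be an algebraic extension of $k(T)$ and let $A_1,\dots,A_r$ be abelian varieties over $k$.
\begin{enumerate}
\item If $r\geq3$, then $K(F;A_1,\dots,A_r)=0$.
\item Suppose that $F$ is perfect and $r\geq 2$. Let $\mathcal M=T(A_1,\dots,A_r)$ be the reciprocity functor of \cite{IR} over $F$, and let $C$ be a smooth projective geometrically connected curve over $k$ with $C(F)\neq\emptyset$. Then the local symbol complex
\[(\mathcal M\otimes^M\mathbb G_m)(F(C))\to\bigoplus_{P\in C_F}\mathcal M(P)\to\mathcal M(F)\]
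is exact.
\end{enumerate}
\end{cor}

Our method uses the Frobenius of the individual factors. It gives nothing for number fields or for non-constant abelian varieties, and it does not prove finite generation of $CH_1$ for an arbitrary abelian variety.

The starting point is Soul\'e's use of partial Frobenius maps. The essential part of the class of a curve $C$ in a product $Y\times Y'$ is killed by the Frobenius polynomial of $C$, evaluated at the Frobenius of $Y$. We let $C$ move in a pencil. The class stays fixed while the polynomial varies, and for each prime $\ell$ we find a member whose polynomial acts invertibly modulo $\ell$. Common factors of Frobenius polynomials in a Lefschetz pencil are a classical tool \cite{KM,Gab}. Pencils were applied to one-cycles over finite fields by C.~Schoen \cite{Sch}, assuming the Tate conjecture for surfaces; see also \cite{ScSu}. We make no such assumption.

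For $\ell\neq p$ the Picard--Lefschetz formula suffices (Section 3). For $\ell=p$ we need ordinary members with controlled unit roots, on a surface which may itself be far from ordinary. Section 5 proves that the variable part of the Jacobian is generically ordinary in suitable linear systems on such a surface, and that its monodromy modulo $p$ is irreducible and contains a pseudo-reflection. Generic ordinarity for complete intersections in projective space is due to N.~Koblitz \cite{Ko}, for the Hasse--Witt matrix, and L.~Illusie \cite{Il}. Our use of supersingular elliptic components is modelled on the study of $p$-rank strata in \cite{FvdG,AP}.

\begin{notation}
The field $k$ has $q$ elements and $k_d$ is its extension of degree $d$. Varieties are smooth, projective and geometrically connected, except for members of linear systems. By the Lang--Weil estimates, a geometrically irreducible $k$-scheme of finite type has a $k_d$-point for every large $d$. In particular, every variety has a zero-cycle of degree one. \emph{General} means lying in a suitable dense open set.
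\end{notation}

\section{Review of Definitions}

\subsection{Somekawa $K$-groups}\label{defK}
Let $A_1,\dots,A_r$ be abelian varieties over a field $F$. The group $K(F;A_1,\dots,A_r)$ is generated by symbols $\{a_1,\dots,a_r\}_{L/F}$, where $L/F$ is finite and $a_i\in A_i(L)$. The relations are multilinearity, the projection formula, and
\[\sum_v\ord_v(h)\{a_1(v),\dots,a_r(v)\}_{F(v)/F}=0.\]
Here $v$ runs through the places of a function field $E$ in one variable over $F$, $h\in E^\times$ and $a_i\in A_i(E)$. Sending a closed point to the symbol of its coordinates therefore defines a homomorphism
\[CH_0(A_1\times\dots\times A_r)\to K(F;A_1,\dots,A_r).\]
It maps the norm from $L$ of $([a_1]-[0])\times\dots\times([a_r]-[0])$ to $\{a_1,\dots,a_r\}_{L/F}$.

\subsection{Correspondences on a pointed curve}
Let $C$ be a curve over a finite field, with a rational point $o$ and Jacobian $J$. The group of classes in $\Pic(C\times C)$ that are trivial on $o\times C$ and on $C\times o$ is isomorphic to $\End(J)$. The class $\Gamma_\varphi$ attached to $\varphi$ restricts to $\varphi(c-o)$ on $C\times c$. Let $\pi$ be the Frobenius endomorphism of $J$ and $\pi'$ its Rosati dual. Both are central, and
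\begin{gather}
[\Delta_C]=\Gamma_1+[C\times o]+[o\times C],\label{diag}\\
(\Fr_C\times1)_*\Gamma_\varphi=\Gamma_{\pi\varphi},\qquad
(1\times\Fr_C)_*\Gamma_\varphi=\Gamma_{\pi'\varphi}.\label{frob}
\end{gather}

\subsection{The variable part of a Jacobian}\label{var}
Let $u:X\to A$ be a morphism from a variety to an abelian variety. A class $x\in CH_1(X)$ defines a homomorphism
\[\lambda_x:A^\vee\to A,\qquad \mathcal L\mapsto\operatorname{sum}\bigl(u_*(x\cdot u^*\mathcal L)\bigr),\]
which is additive in $x$. We call $x$ \emph{$\ell$-unimodular} if $\lambda_x$ is an isogeny of degree prime to $\ell$.

Suppose that such an $x$ is the class of a curve $C\to X$ with Jacobian $J$. Let $a:J\to A$ and $a^\vee:A^\vee\to J$ be the push-forward and the pull-back. Then $\lambda_x=aa^\vee$, and
\[\varepsilon=a^\vee\lambda_x^{-1}a\in\End(J)\otimes\Z_{(\ell)}\]
is a Rosati-symmetric idempotent. We write $B(C)\subset J$ for the abelian subvariety defined by $1-\varepsilon$. The map $A^\vee\times B(C)\to J$ is an isogeny of degree prime to $\ell$. For $\ell\neq p$ the Weil pairing on $B(C)[\ell]$ is nondegenerate.

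\subsection{Exact forms}
We write $\Car$ for the Cartier operator. In a family of smooth curves we use the relative operator, which is linear over the base and commutes with base change. For a curve $D$ over an algebraically closed field, $\Ex(D)$ denotes the kernel of $\Car$ on $H^0(D,\Omega^1)$. An abelian variety is ordinary if and only if $\Car$ is injective on its invariant $1$-forms.

A form $\eta\in\Ex(D)$ has at each point $P$ a local primitive $\int_P\eta$ vanishing at $P$. If $\psi=dh$ is an exact rational form, the residue theorem gives
\begin{equation}\label{res}
\sum_{P\in D}\Res_P\Bigl(\psi\int_P\eta\Bigr)=-\sum_{P\in D}\Res_P(h\eta)=0.
\end{equation}

\section{The vanishing theorem}

\begin{conv}
In this section $X$ is a variety over $k$, and $u=(u_i):X\to A=\prod_iA_i$ is a morphism to a finite nonempty product of abelian varieties, possibly zero.
\end{conv}

We impose two conditions on $u$.

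\begin{ass}\label{AS1}
Over $\overline k$, the map $u^*$ is bijective on $H^1(-,\cO)$, on $H^0(-,\Omega^1)$, and on $H^1_{\text{\rm\'et}}(-,\Z/\ell)$ for every prime $\ell\neq p$.
\end{ass}

\begin{ass}\label{AS2}
There is a class $w\in CH_1(X)$ such that $\lambda_w$ is an isomorphism.
\end{ass}

\begin{defn}
Let $\Lambda\simeq\PP^1_k$ be a pencil of curves $C_t$ of $\ell$-unimodular class on a surface mapping to $A$. We call $\Lambda$ \emph{$\ell$-good} if for every sufficiently large $d$, with $q^d\equiv1\bmod\ell$ in case $\ell\neq p$, there is a $t\in\Lambda(k_d)$ such that
\begin{enumerate}
\item $C_t$ is smooth and $B(C_t)(k_d)$ has order prime to $\ell$;
\item $B(C_t)$ is ordinary, in case $\ell=p$.
\end{enumerate}
\end{defn}

\begin{prop}\label{good}
Let $S\to A$ be a morphism from a surface satisfying Assumption \ref{AS1}, and let $M$ be a very ample $\ell$-unimodular divisor on $S$. If $\ell=p=2$, suppose that $D\cdot(K_S+M)$ is odd for some divisor $D$. Then there are an integer $r\geq1$ prime to $\ell$ and a dense open subset of the Grassmannian of lines in $|rM|$ all of whose points over finite extensions of $k$ are $\ell$-good pencils.
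\end{prop}

\begin{proof}
The case $\ell=p$ is treated in Section 5. Suppose $\ell\neq p$, and take $r\geq2$ prime to $\ell$. The Lefschetz pencils form a dense open set \cite[XVII, 2.5]{SGA7}. Fix one, and rename its field of definition $k$. Let $V$ be the geometric generic fibre of the local system $B(C_t)[\ell]$, and let $G_0\subset\operatorname{Sp}(V)$ be the geometric monodromy group. It is generated by inertia groups.

By the Picard--Lefschetz theorem \cite[XV]{SGA7}, a generator of inertia acts on $H^1(C_{\overline t},\Z/\ell)$ by $v\mapsto v\pm\langle v,\delta\rangle\delta$, and the cohomology of the singular fibre is $\delta^\perp$. An invariant class is orthogonal to $\delta$, also when $\delta=0$. So a class invariant under the whole monodromy is a global section of the first direct image on $\Lambda_{\overline k}$. The total space of the pencil has a section, so by the Leray spectral sequence such a class comes from $S_{\overline k}$, hence from $A_{\overline k}$. Therefore $V^{G_0}=0$, and $G_0$ is generated by symplectic transvections.

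We claim that every coset of $G_0$ in $\operatorname{Sp}(V)$ contains an element without nonzero fixed vectors. Choose $h$ in the coset with $\Fix(h)$ of minimal dimension, and suppose $\Fix(h)\neq0$. Some transvection $T(v)=v+c\langle v,\delta\rangle\delta$ in $G_0$ acts nontrivially on $\Fix(h)$. Thus $\delta\notin\Fix(h)^\perp=(h-1)V$, and the same holds for $h\delta$. The equation $hTv=v$ reads $(h-1)v=-c\langle v,\delta\rangle h\delta$, so both sides vanish. Hence $\Fix(hT)=\Fix(h)\cap\delta^\perp$, a contradiction.

If $q^d\equiv1\bmod\ell$, the Frobenius elements at the $k_d$-points lie in one coset of $G_0$ in $\operatorname{Sp}(V)$. For large $d$ they fill it up to conjugacy, by the Chebotarev density theorem. This gives the required $t$.
\end{proof}

Now let $f:X\to Y$ and $f':X\to Y'$ be morphisms of varieties. For an isogeny $\lambda:A^\vee\to A$ of degree prime to $\ell$, let $\mathcal P_\lambda\in\Pic(A\times A)\otimes\Z_{(\ell)}$ be the pull-back of the Poincar\'e class by $1\times\lambda^{-1}$. This makes sense because the pull-back is additive in the homomorphism $A\to A^\vee$. For $x,x'\in CH_1(X)$ put
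\[\beta_\lambda(x,x')=(f\times f')_*\bigl((x\times x')\cdot(u\times u)^*\mathcal P_\lambda\bigr)\in CH_1(Y\times Y')\otimes\Z_{(\ell)}.\]

\begin{prop}\label{identity}
Let $\iota:S\to X$ be a morphism from a surface. Let $\Lambda$ be an $\ell$-good pencil of ample curves on $S$ with a $k$-rational base point, whose image $o\in X(k)$ satisfies $u(o)=0$. Then $x=\iota_*[C_t]$ satisfies
\begin{equation}\label{main}
(f,f')_*x=f_*x\times[f'(o)]+[f(o)]\times f'_*x+\beta_{\lambda_x}(x,x)
\end{equation}
in $CH_1(Y\times Y')\otimes\Z_{(\ell)}$.
\end{prop}

\begin{proof}
Let $\rho$ be the left side minus the right side. Consider the commuting operators $\Phi=(\Fr_Y\times1)_*$ and $\Phi'=(1\times\Fr_{Y'})_*$, where $\Fr$ is the $q$-Frobenius.

Let $d$ be prime to $\ell$, so that base change to $k_d$ is injective on Chow groups with $\Z_{(\ell)}$-coefficients. Let $C=C_t$ be a smooth member over $k_d$, pointed by the base point. For an endomorphism $\varphi$ of its Jacobian, write $\langle\varphi\rangle$ for the push-forward of $\Gamma_\varphi$ to $(Y\times Y')_{k_d}$. The class $\Gamma_\varepsilon$ is the pull-back of $\mathcal P_{\lambda_x}$, so $\langle\varepsilon\rangle=\beta_{\lambda_x}(x,x)$ by the projection formula. By \eqref{diag}, $\rho$ becomes $\langle1-\varepsilon\rangle$ over $k_d$. By \eqref{frob}, for every polynomial $R$ with integer coefficients,
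\begin{equation}\label{kill}
R(\pi,\pi')=0\text{ on }B(C_t)\quad\Longrightarrow\quad R(\Phi^d,\Phi'^d)\rho=0.
\end{equation}

Apply this to one smooth member. It shows that $N=\Z_{(\ell)}[\Phi,\Phi']\rho$ is a finitely generated $\Z_{(\ell)}$-module. For $\ell=p$ it also shows that $\Phi\Phi'$ is nilpotent on $N/pN$, since $\pi\pi'=q^d$.

Now choose a large $d$ prime to $\ell$ which is divisible by the orders of all nonzero eigenvalues of $\Phi$ and $\Phi'$ on $N\otimes\overline\F_\ell$, and by the order of $q$ modulo $\ell$ if $\ell\neq p$. Put
\[(\Theta,\vartheta)=(\Phi^d,\pi)\text{ if }\ell\neq p,\qquad
(\Theta,\vartheta)=(\Phi^d+\Phi'^d,\pi+\pi')\text{ if }\ell=p.\]
The eigenvalues of $\Theta$ on $N/\ell N$ lie in $\{0,1\}$.

Choose $t\in\Lambda(k_d)$ as in the definition of a good pencil, and let $R$ be the characteristic polynomial of $\vartheta$ on $B(C_t)$. Then $R(0)$ and $R(1)$ are prime to $\ell$. For $\ell\neq p$ they are a power of $q$ and the order of $B(C_t)(k_d)$. For $\ell=p$, ordinarity shows that the roots $\alpha+q^d/\alpha$ of $R$ reduce to the unit roots of $\pi$. None of these reduces to $1$, as $B(C_t)(k_d)$ has order prime to $p$.

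Thus $R(\Theta)$ is invertible on $N/\ell N$. It is zero by \eqref{kill}, and Nakayama's lemma gives $N=0$.
\end{proof}

\begin{thm}\label{van}
Suppose that Assumptions \ref{AS1} and \ref{AS2} hold. Let $z\in CH_1(X)$ have zero push-forward under each of the morphisms $(f,u_i)$, $(f',u_i)$ and $(u_i,u_j)$. Then $(f,f')_*z=0$ in $CH_1(Y\times Y')$.
\end{thm}

\begin{proof}
It suffices to prove this after tensoring with $\Z_{(\ell)}$, for each prime $\ell$. We may then replace $k$ by extensions of degree prime to $\ell$.

Let $E$ be the disjoint union of the normalizations of the curves occurring in representatives of $z$ and $w$. Embed $E$ in $X\times\PP^n$ over $X$, with $n\geq3$. By \cite[Theorem 1.1]{Po2}, a smooth one-dimensional subscheme of a variety of dimension at least three over $k$ lies on smooth hypersurface sections of arbitrarily large degree. Cutting repeatedly, we obtain a surface $S\supset E$.

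If the degrees are large, each step preserves the three groups of Assumption \ref{AS1}. For \'etale cohomology this is the weak Lefschetz theorem. For the other two it follows from the restriction and conormal sequences, since $H^i(\cO(-m))$ and $H^i(\Omega^1(-m))$ vanish for $i\le2$ and $m\gg0$ in dimension at least three.

After extending $k$, blow up a rational point of $S$, and call the result $\iota:S\to X$. It still satisfies Assumption \ref{AS1}. It carries divisors $D_z$ and $D_w$, pulled back from the previous surface, with $\iota_*D_z=z$ and $\iota_*D_w=w$. Take $H$ ample, and $m$ so large that
\[M_0=D_w+\ell mH,\qquad M_1=D_w+D_z+\ell mH\]
are very ample. Put $x_i=\iota_*M_i$.

The component $A_j^\vee\to A_i$ of $\lambda_z$ depends only on $(u_i,u_j)_*z$, so $\lambda_z=0$. Hence $\lambda_{x_0}=\lambda_{x_1}=:\lambda$. This is congruent to $\lambda_w$ modulo $\ell$, so both classes are $\ell$-unimodular. If $\ell=2$, the exceptional curve has odd intersection with $K_S+M_i$. Thus Proposition \ref{good} applies to $M_0$ and $M_1$, and gives integers $r_0,r_1$.

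The triples consisting of a point of $S$ and of pencils in $|r_0M_0|$ and $|r_1M_1|$ having it as a base point form a geometrically irreducible variety, which dominates both Grassmannians. After a further extension of $k$, we therefore have two $\ell$-good pencils with a common rational base point. Translate $u$ so that this point maps to $0$; the hypotheses are unaffected. Both sides of \eqref{main} are homogeneous of degree one in $x$, so \eqref{main} holds for $x_0$ and $x_1$.

Finally, $\mathcal P_\lambda$ is a sum of classes pulled back from the products $A_i\times A_j$. By the projection formula, $\beta_\lambda(x,x')$ depends only on the classes $(f,u_i)_*x$ and $(f',u_j)_*x'$. Hence the right sides of \eqref{main} for $x_0$ and for $x_1=x_0+z$ are equal. Subtracting gives $(f,f')_*z=0$.
\end{proof}

\section{Examples and consequences}

\subsection{Products of four varieties}
Let $X=X_1\times\dots\times X_4$, and choose zero-cycles $o_i$ of degree one on $X_i$. Let $e_i$ be the endomorphism of $CH_1(X)$ which pushes forward along $X_i$ and then takes the product with $o_i$. The $e_i$ are commuting idempotents. Put $\Pi=\prod_i(1-e_i)$. Theorem \ref{cube} is equivalent to $\Pi=0$.

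\begin{proof}[Proof of Theorem \ref{cube}]
Suppose first that the $X_i$ are curves. Let $u_i:X\to J_i$ be the projection followed by the Abel--Jacobi map defined by $o_i$. Assumption \ref{AS1} follows from the K\"unneth formulas. Assumption \ref{AS2} holds for $w=\sum_i[X_i]\times\prod_{j\neq i}o_j$. Let $f$ and $f'$ be the projections to $X_1\times X_2$ and $X_3\times X_4$. Each morphism in the hypothesis of Theorem \ref{van} factors through a product of three factors, and $(f,f')$ is the identity. So $z=0$.

In general we must show that $\Pi\nu_*[C]=0$, where $\nu=(\nu_i):C\to X$ is the normalization of an integral curve. The operator $\Pi$ commutes with norms, so we may assume that $C$ is geometrically connected. Let $o$ be a zero-cycle of degree one on $C$. The zero-cycle $c_i=\nu_{i*}o-o_i$ has degree zero. By \cite{Po1} it comes from a curve $j_i:D_i\to X_i$.

The class $\Pi\nu_*[C]$ is the image of the small diagonal of $C^4$ under the product of the correspondences
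\[\operatorname{graph}(\nu_i)-C\times o_i=\nu_i\circ(\Delta_C-C\times o)+j_i\circ(C\times c_i).\]
Both correspondences in parentheses vanish when composed with the map to a point. Expanding, we see that $\Pi\nu_*[C]$ is a sum of push-forwards of one-cycles on products of four curves, each having zero projections. These vanish by the first case.
\end{proof}

\subsection{Finite generation}

\begin{proof}[Proof of Theorem \ref{fg}]
Let $X=C_1\times\dots\times C_n$ with $n\geq3$. Apply Theorem \ref{cube} to $C_1,C_2,C_3$ and $C_4\times\dots\times C_n$. By induction on $n$, push-forward gives an injection
\[CH_1(X)\hookrightarrow\bigoplus_{i_1<i_2<i_3}CH_1(C_{i_1}\times C_{i_2}\times C_{i_3}).\]

The case of at most three factors is known \cite{Sou,CTSS}, and we recall the argument. A zero-cycle of degree one gives an integral decomposition $h(C_i)=\mathbf 1\oplus h_1(C_i)\oplus\mathbb L$. All but one of the resulting summands of $CH_1(C_1\times C_2\times C_3)$ are summands of $\Pic$ or of $CH_0$ of a surface. They are finitely generated, the latter by \cite{KS}. The remaining summand comes from $h_1\otimes h_1\otimes h_1$. On it each partial Frobenius satisfies the Weil polynomial of its curve, and their product is $q$. It is therefore killed by the nonzero integer $\prod(q-\alpha_1\alpha_2\alpha_3)$, where $\alpha_i$ runs through the Weil numbers of $C_i$. It is finite because the torsion of $CH^2$ of a variety over a finite field is finite \cite{CTSS}.

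For the last assertion, enlarge $k$ to the constant field of $F$ and write $F=k(D)$. Then $CH_0(X_F)$ is a quotient of $CH_1(D\times X)$.
\end{proof}

\subsection{Zero-cycles over function fields}

\begin{cor}\label{triple}
Let $X_1,X_2,X_3$ be varieties over $k$, let $F$ be algebraic over $k(T)$, and let $y_i\in CH_0((X_i)_F)$ have degree zero. Then $y_1\times y_2\times y_3=0$.
\end{cor}

\begin{proof}
We may assume $F=k(D)$ for a curve $D$. Extend $y=y_1\times y_2\times y_3$ to a one-cycle $z$ on $X_1\times X_2\times X_3\times D$. Restriction to the generic fibre over $D$ kills the image of $e_4$. It commutes with $e_1,e_2,e_3$, and these kill $y$. So $y$ is the restriction of $\Pi z=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{som}]
By Section \ref{defK}, every symbol is the image of a product of $r$ zero-cycles of degree zero over a finite extension of $F$. For $r\geq3$ this product is zero by Corollary \ref{triple}. This proves (1). By \cite[Theorem 5.4 and Example 5.6]{Gaz}, the homology of the complex in (2) is $K(F;A_1,\dots,A_r,J)$, where $J$ is the Jacobian of $C$. It vanishes by (1).
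\end{proof}

\subsection{The case $A=0$}

\begin{cor}
Let $Y_1,\dots,Y_n$ be varieties for which the three groups of Assumption \ref{AS1} vanish. Then $CH_1(\prod_iY_i)\simeq\bigoplus_iCH_1(Y_i)$. In particular, if the $Y_i$ are K3 surfaces or smooth surfaces in $\PP^3$, this is the finitely generated group $\bigoplus_i\Pic(Y_i)$.
\end{cor}

\begin{proof}
The hypothesis is stable under products, so we may take $n=2$. The map is injective by Theorem \ref{van} with $A=0$, and zero-cycles of degree one give a section.
\end{proof}

\section{The $p$-primary case}

It remains to prove Proposition \ref{good} for $\ell=p$.

\begin{conv}
Until the last proof we work over $\overline k$, with $S\to A$ and $M$ as in Proposition \ref{good}.
\end{conv}

\subsection{Generic ordinarity}
Suppose that three smooth curves $D_1,D_2,D_3$ on a surface pass through a point $P$ with distinct tangents. The cokernel of $T_P^*\to\bigoplus_jT_P^*D_j$ has dimension one. Evaluation at $P$ thus defines, up to a scalar, a linear form $\chi_P$ on $\bigoplus_j\Ex(D_j)$. It vanishes on $(\omega_j)$ exactly when the values $\omega_j(P)$ come from one covector of the surface.

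\begin{lem}\label{tail}
Let $D_1,D_2,D_3$ be smooth curves on a surface, meeting pairwise transversally, and let $P_1,\dots,P_c$ be the points lying on all three. Suppose that $C=D_1+D_2+D_3$ is very ample, that the $1$-jets of a section of $\cO(C)$ at the $P_i$ can be prescribed simultaneously, and that the $\chi_{P_i}$ are linearly independent. Then a general $C'\in|C|$ satisfies
\[\dim\Ex(C')\leq\sum_j\dim\Ex(D_j)-c.\]
\end{lem}

\begin{proof}
\emph{Step 1: a section $\psi$ of the dualizing sheaf $\omega_C$ which is exact on the smooth locus is regular on each $D_j$.}

All its residues vanish, so it has no pole at a node. Near $P_i$ write $\psi=\sigma_i\psi_i$, where $\psi_i$ generates $\omega_C$. The form $\psi_i$ has a double pole on each branch. For $\eta=(\eta_j)\in\bigoplus_j\Ex(D_j)$, formula \eqref{res} gives
\[\sum_i\sigma_i(P_i)\sum_j\Res_{P_i,D_j}\Bigl(\psi_i\int_{P_i}\eta_j\Bigr)=0.\]
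The inner sum is a nonzero linear function of the three values $\eta_j(P_i)$. It vanishes if the three primitives come from one function on the surface, by the definition of $\omega_C$. So it is a nonzero multiple of $\chi_{P_i}(\eta)$. By independence $\sigma_i(P_i)=0$. The remaining poles are simple with zero residue, so there are none.

\emph{Step 2: a smoothing.} Let $s$ be an equation of $C$. In local coordinates $x,y$ at $P_i$, let $f_3(x,y)$ be its leading cubic form. If $p$ is odd, choose a linear form $l$ such that the double cover of $\PP^1$ branched at the zeros of $f_3l$ is a supersingular elliptic curve. If $p=2$, put $l=1$. In both cases the projective closure $E$ of $f_3+l=0$ is a smooth supersingular cubic. For $p=2$ it is the Fermat cubic.

Choose a section $s'$ having such a $1$-jet $l$ at each $P_i$, and a section $s''$ defining a smooth curve. Put
\[s_t=s+t^2s'+t^4s''\quad(p\text{ odd}),\qquad s_t=s+t^3s'+t^4s''\quad(p=2).\]
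This defines a family over $\overline k[[t]]$ with smooth generic fibre. The sections of its relative dualizing sheaf that are exact on the generic fibre form a saturated module, of rank at least $\dim\Ex(C')$. It suffices to show that the reduction $\omega^{(0)}$ of such a section $\omega$ lies in $\bigoplus_j\Ex(D_j)$ and is killed by every $\chi_{P_i}$.

\emph{Step 3.} The family is constant modulo $t^2$. So $\omega\equiv\omega^{(0)}+t\omega^{(1)}$, where both forms are exact on the smooth locus of $C$. By Step 1 both are regular on the $D_j$. Near $P_i$ write $\omega=\sigma\Res(dx\wedge dy/s_t)$. The conductor of an ordinary triple point is $(x,y)^2$, so
\[\sigma=f_2(x,y)+bt^2+(\text{terms of degree}\geq3\text{ in }x,y,t),\]
where $b$ is a constant and $f_2$ is a quadratic form.

Substitute $x=tX$, $y=tY$. Then $t^{-3}s_t$ reduces to $f_3+l$, and $t^{-1}\omega$ reduces to $(f_2(X,Y)+b)\psi_E$, where $\psi_E$ is the standard regular form on $E$. This reduction is therefore exact. As $E$ is supersingular, we may apply \eqref{res} with $\eta=\psi_E$. The result is a linear condition on $f_2$, in which the values of $f_2$ at the three points at infinity occur with nonzero coefficients.

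The two partial derivatives of $f_3$ satisfy this condition, because they arise from the exact forms $dX$ and $dY$. They are linearly independent, as one checks on $xy(x+y)$. So they span the solutions, and $f_2$ is a combination of them. Hence $\omega^{(0)}$ agrees at $P_i$, on all three branches, with one combination of $dx$ and $dy$. That is, $\chi_{P_i}(\omega^{(0)})=0$.
\end{proof}

\begin{prop}\label{ord}
There are arbitrarily large $r$ prime to $p$ such that
\begin{enumerate}
\item $B(C)$ is ordinary for general $C\in|rM|$;
\item $|rM|$ contains an integral curve whose only singularity is an ordinary triple point and whose normalization $\widetilde C$ has $B(\widetilde C)$ ordinary.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e(m)$ be the dimension of $\Ex(D)$ for general $D\in|mM|$. Let $e_0$ be the dimension of the kernel of $\Car$ on $H^0(S,\Omega^1)=H^0(A,\Omega^1)$. For large $m$, restriction of $1$-forms to $D$ is injective, so $e(m)\geq e_0$. Equality holds exactly when all of $\Ex(D)$ comes from $S$. For a smooth curve $D\to S$ of $p$-unimodular class, $B(D)$ is ordinary if and only if $\dim\Ex(D)=e_0$.

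\emph{Step 1: general position.} Let $\gamma$ be the genus of a smooth member of $|M|$. Degenerate $D$ to a nodal union of $m$ such members. Limits of exact forms have no residues, so $e(m)\leq m\gamma$.

On the other hand, sections of $mM$ have arbitrary $2$-jets at $n$ general points once $m\geq6\lceil\sqrt n\rceil$. Indeed, they include the polynomials of degree at most $m$ in two generically \'etale coordinates, and one can place the points over a square grid. By Castelnuovo--Mumford regularity, $mM$ minus the exceptional curves is very ample on the blow-up of $n$ general points, once $m$ exceeds a constant times $\sqrt n$.

Take $m$ large, $m_1=m$ and $m_2,m_3\in\{m,m+1\}$. Put $b=(m+1)\gamma+1$. Let $\Sigma$ be a set of $5b$ or $5b+1$ general points. Since $b=O(m)$, the preceding paragraph applies. General curves $D_j\in|m_jM|$ through $\Sigma$ are smooth and pairwise transversal, and have no other triple point. Moreover:
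\begin{enumerate}
\item[(a)] A nonzero element of $\Ex(D_j)$ vanishes at fewer than $b$ points of $\Sigma$.
\item[(b)] Let $\Theta\subset\bigoplus_{P\in\Sigma}T_P^*S$ be a subspace of dimension at most $h$, fixed before $D_j$ is chosen. If $\theta\in\Theta$ restricts to zero on $D_j$ at every point of $\Sigma$, then $\theta$ has at most $h$ nonzero components.
\end{enumerate}
Here (a) holds because the points are general on $D_j$. For (b), the tangent directions of $D_j$ are general, and $\PP(\Theta)$ cannot dominate $(\PP^1)^{h+1}$.

\emph{Step 2: an inequality.} A pair of forms on two transversal curves determines a covector at each common point. Let $\Theta(D_2,D_3)$ be the resulting image of $\Ex(D_2)\oplus\Ex(D_3)$ in $\bigoplus_{P\in\Sigma}T_P^*S$. It has dimension at most $2b$.

Let $Z\subset\bigoplus_j\Ex(D_j)$ be the common kernel of the $\chi_P$, $P\in\Sigma$. The projection $Z\to\Ex(D_1)$ is injective. Indeed, if $\omega_1=0$, then by (b) the element of $\Theta(D_2,D_3)$ given by $(\omega_2,\omega_3)$ vanishes at $3b$ or more points. So $\omega_2=\omega_3=0$ by (a).

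Choose $\Sigma'\subset\Sigma$ such that the $\chi_P$ with $P\in\Sigma'$ form a basis of the span of all the $\chi_P$. Each $\Ex(D_j)$ has its generic dimension, so these forms remain independent for a general triple of curves through $\Sigma'$. Lemma \ref{tail}, applied to such a triple, gives
\begin{equation}\label{ineq}
e(m_1+m_2+m_3)\leq\dim Z\leq e(m).
\end{equation}

We can also take $5b+1$ points, blow up one of them with exceptional curve $E_0$, and run the same argument with the strict transforms and the other $5b$ points. This shows that a general member $\widetilde C$ of $|(m_1+m_2+m_3)M-3E_0|$ satisfies
\begin{equation}\label{ineq2}
\dim\Ex(\widetilde C)\leq e(m).
\end{equation}

\emph{Step 3: if $m$ is large and $e(3m)=e(m)$, then $e(m)=e_0$.} Take all $m_j=m$. By \eqref{ineq} and symmetry, each projection $Z\to\Ex(D_j)$ is bijective. So we get a linear map $\Ex(D_1)\to\Theta(D_2,D_3)$ lifting evaluation on $\Sigma$.

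Compare it with the map obtained from another general pair $D_2',D_3'$. The difference has values in $\Theta(D_2,D_3)+\Theta(D_2',D_3')$, so by (b) at most $4b$ of its components are nonzero. The set of nonzero components is constant on a dense open subset of the irreducible space of all choices. It is therefore invariant under permutations of the points, so it is empty.

Hence the image $\Theta_\Sigma$ of $Z$ in $\bigoplus_PT_P^*S$ is independent of $D_2,D_3$. By symmetry it is independent of $D_1$ as well. Each $\theta\in\Theta_\Sigma$ thus determines, on a general $D\in|mM|$ through $\Sigma$, a unique $\omega_D\in\Ex(D)$ agreeing with $\theta$ on $\Sigma$. All of $\Ex(D)$ is obtained in this way.

Fix $\Sigma$ with $5b$ points and fix $\theta\in\Theta_\Sigma$. Let $Q$ be a further general point, and let $D$ be general through $\Sigma\cup\{Q\}$. Let $\theta'\in\Theta_{\Sigma\cup\{Q\}}$ be the element determining $\omega_D$. By (b), $\theta$ and $\theta'$ differ at no more than $2b$ points of $\Sigma$. By (a), they determine the same form on every general $D'$ through $\Sigma\cup\{Q\}$. So the values $\omega_{D'}(Q)$ are all restrictions of a single covector $\theta'_Q$.

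The map $(D',Q)\mapsto\omega_{D'}(Q)$ is rational. Taking for $D'$ the members through $Q$ of two general pencils, we see that the $\theta'_Q$ are the values of a rational $1$-form $\omega$ on $S$. It satisfies $\omega|_D=\omega_D$ for general $D$ through $\Sigma$. If $\omega$ had a polar curve, a general $D$ would meet it outside $\Sigma$, at a general point and with a general tangent, and $\omega_D$ would have a pole. So $\omega$ is regular, and $e(m)=e_0$.

\emph{Step 4.} By \eqref{ineq} the sequence $e(3^j)$ is eventually non-increasing, hence eventually constant. By Step 3 its limit is $e_0$. For large $j$, take $m=3^j$ and choose $r\in\{3m+1,3m+2\}$ prime to $p$. Then (1) follows from \eqref{ineq}. Part (2) follows from \eqref{ineq2}, since a general $\widetilde C$ is smooth, connected and transversal to $E_0$.
\end{proof}

\subsection{The monodromy modulo $p$}
Fix a sufficiently large $r$ as in Proposition \ref{ord}. Put $L=\cO(rM)$, $\PP=|L|$ and $W=H^2(S,L^{-1})$. The space $W$ is dual to $H^0(S,\omega_S\otimes L)$. Define a vector bundle $\cE$ on $\PP$ by
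\begin{equation}\label{bundle}
0\to\cE\to W\otimes\cO(-1)\to H^2(S,\cO)\otimes\cO\to0,
\end{equation}
where the map is multiplication by the universal section. The fibre of $\cE$ at a curve $C_s$ is $H^1(C_s,\cO)/H^1(S,\cO)$.

The absolute Frobenius acts on \eqref{bundle} by a $p$-linear map $\phi$. On $W$, at the point $s$, it is $\phi_s(v)=s^{p-1}v^p$. Thus
\begin{equation}\label{dual}
\langle\phi_s(v),\sigma\rangle=\langle v,\Car(s^{p-1}\sigma)\rangle^p
\qquad\text{for }\sigma\in H^0(\omega_S\otimes L).
\end{equation}

Let $\kappa$ be the function field of $\PP$. By Proposition \ref{ord}(1), $\phi$ is bijective on a general fibre of $\cE$. Hence $\cE\otimes\kappa^{\rm sep}=V\otimes_{\F_p}\kappa^{\rm sep}$, where
\[V=H^1(C_{\overline\kappa},\F_p)/H^1(S,\F_p)\]
is the space of $\phi$-fixed vectors. Let $G_0\subset\operatorname{GL}(V)$ be the image of the Galois group of $\kappa$.

\begin{lem}\label{const}
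No proper nonzero subspace of $W$ is stable under all the $\phi_s$.
\end{lem}

\begin{proof}
Put $R_n=H^0(\cO(nM))$ and $\Omega_n=H^0(\omega_S(nM))$. By \eqref{dual} we must show the following: a nonzero subspace $U\subset\Omega_r$ with $\Car(s^{p-1}U)\subset U$ for all $s\in R_r$ equals $\Omega_r$.

As $r$ is large and $(p-1)!$ is invertible, the powers $s^{p-1}$ span $R_{(p-1)r}$. The Frobenius direct image of $\cO((p-1)rM)$ is $0$-regular with respect to $M$. So for every $n\geq0$, the space $R_{(p-1)r+pn}$ is spanned by the products $ab^p$ with $a\in R_{(p-1)r}$ and $b\in R_n$. By induction on $e$,
\[\Car^e(R_{(p^e-1)r}U)\subset U.\]

Fix $0\neq\sigma\in U$. Choose $e$ such that $\sigma\notin\fm_P^{[p^e]}$ at every point $P$. Then the map of sheaves $h\mapsto\Car^e(h\sigma)$ is surjective. By Serre vanishing, $\Car^e(R_{p^en-r}\sigma)=\Omega_n$ for all large $n$. Take $n=p^jr$ with $j$ large. Since $r$ is large, Serre vanishing also shows that $\Car:\Omega_{pn}\to\Omega_n$ is surjective for all $n\geq r$. Applying $\Car^j$ gives $U=\Omega_r$.
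\end{proof}

\begin{prop}\label{irr}
The representation $V$ of $G_0$ has no proper nonzero subrepresentation.
\end{prop}

\begin{proof}
\emph{Step 1: if $V'\neq0$ is a subrepresentation, then $G_0$ acts trivially on $V/V'$.}

Let $\cN\subset\cE$ be the saturated $\phi$-stable subsheaf corresponding to $V'$. Put $\mathcal Q=(W\otimes\cO(-1))/\cN$ and $\mathcal Q_1=\cE/\cN$. These are vector bundles outside a subset of codimension two, hence along a general line $\Lambda$. Since $\mathcal Q(1)$ is globally generated,
\[\mathcal Q|_\Lambda\simeq\mathcal Q^+\oplus\cO(-1)^a,\]
where $\mathcal Q^+$ is a sum of line bundles of degree $\geq0$. The subbundle $\mathcal Q^+$ is $\phi$-stable, because its Frobenius pull-back has no nonzero map to $\cO(-1)$. Its inverse image in $W\otimes\cO(-1)$ is $W_\Lambda\otimes\cO(-1)$, where $W_\Lambda$ is the span of the fibres $\cN_t\subset W$ for $t\in\Lambda$. So $W_\Lambda$ is $\phi_s$-stable for every $s\in\Lambda$.

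We show that $a=0$. Fix a general $s$. The sum of the $W_\Lambda$ over any dense set of general lines through $s$ is the span of all general fibres of $\cN$. This span is $\phi_s$-stable and independent of $s$, so it is $W$ by Lemma \ref{const}.

Write $W=W^{\rm bij}\oplus W^{\rm nil}$ for the decomposition into the parts on which $\phi_s$ is bijective and nilpotent. Every stable subspace decomposes accordingly. There are only finitely many stable subspaces of $W^{\rm bij}$, since they are spanned by fixed vectors. By the preceding paragraph, no proper one can equal $W_\Lambda\cap W^{\rm bij}$ for a dense set of lines. Thus, for a general pair $s\in\Lambda$, the map $\phi_s$ is nilpotent on $W/W_\Lambda$.

It is bijective on the fibre of $\mathcal Q_1$, so the map $\mathcal Q_1|_\Lambda\to\cO(-1)^a$ is zero. By \eqref{bundle}, $\cO(-1)^a$ is then a quotient of a trivial bundle, and $a=0$.

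It follows that $\deg\mathcal Q_1|_\Lambda=\deg\mathcal Q|_\Lambda\geq0$. The determinant of $\phi$ on $\mathcal Q_1|_\Lambda$ is a nonzero section of $(\det\mathcal Q_1)^{1-p}$, so it vanishes nowhere. Hence the local system $V/V'$ is unramified on $\Lambda\simeq\PP^1$, and is trivial there. By Bertini's irreducibility theorem \cite{Jou}, a general line has monodromy group $G_0$. This proves Step 1.

\emph{Step 2: $V$ has no nonzero invariant linear form.}

Such a form gives a linear map $\omega:\cE_\kappa\to\kappa$ with $\omega(\phi v)=\omega(v)^p$. Along a divisor, the largest pole order $n$ of $\omega$ on local sections satisfies $pn\leq n$. So $\omega$ is a global section of $\cE^\vee$. By \eqref{bundle} and $H^1(\PP,\cO)=0$, it lifts to a linear map
\[\sigma:H^0(L)\to H^0(\omega_S\otimes L).\]
On the curve $C_s$, it is given up to sign by the form $\Res(\sigma(s)/s)$.

Fix $P\in S$, local coordinates, and a trivialization of $L$. Let $s\in\fm_P^2$ have quadratic part $ax^2+bxy+cy^2$. Evaluation at $P$ is an element $v_P\in\cE_s$. By \eqref{dual}, $\phi_s(v_P)=hv_P$, where $h$ is the coefficient of $(xy)^{p-1}$ in $(ax^2+bxy+cy^2)^{p-1}$. Thus $h=(b^2-4ac)^{(p-1)/2}$ for $p$ odd, and $h=b$ for $p=2$. On the space of these $s$, the linear function $\tau(s)=\sigma(s)(P)$ satisfies
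\[\tau^p=h\tau.\]

If $p$ is odd, this forces $\tau=0$, because $b^2-4ac$ is irreducible. If $p=2$, then $\tau=0$ or $\tau=b$. Both are closed conditions on $P$, so the same alternative holds everywhere. Suppose $\tau=b$. Choose $n$ such that $L_1=D+2nM$ is very ample, where $D$ is the divisor of Proposition \ref{good}. As $r$ is large and odd, $L_2=rM-L_1$ is very ample and
\[L_1\cdot L_2\equiv D\cdot(K_S+M)\equiv1\pmod2.\]
Take $s=s_1s_2$, with $s_i$ a general section of $\cO(L_i)$. On the curve $s_1=0$, the form $\Res(\sigma(s)/s)$ has an odd number of poles, each with residue $1$. This is impossible.

So in every case $\sigma(s)(P)$ depends only on the $1$-jet of $s$ at $P$. That is, $\sigma$ is induced by a map from the bundle of $1$-jets of $L$ to $\omega_S\otimes L$. Its restriction to $\Omega^1_S\otimes L$ is the wedge product with a form $\theta\in H^0(S,\Omega^1)$. Hence, for $C_s$ smooth, the value of $\omega$ at $s$ is $\pm\theta|_{C_s}$.

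As a linear form on $H^1(C_s,\cO)$, this value kills $H^1(S,\cO)$. But the pairing between $H^0(A,\Omega^1)$ and $H^1(A,\cO)$ defined by $C_s$ is the differential of $\lambda_{rM}$, so it is perfect. By Assumption \ref{AS1}, $\theta=0$, and so $\omega=0$.
\end{proof}

The parity condition cannot be dropped. In characteristic two, the Jacobian of an ordinary plane curve of odd degree at least three over a finite field always has a rational point of order two; see \cite{CEZ}.

A \emph{pseudo-reflection} is an automorphism $T$ such that $T-1$ has rank one.

\begin{lem}\label{refl}
The group $G_0$ contains a pseudo-reflection.
\end{lem}

\begin{proof}
For a geometric point $y$ of $\PP$, put $V_y=H^1(C_y,\F_p)/H^1(S,\F_p)$. If $C_y$ is reduced, the cospecialization map $V_y\to V$ is injective, by the surjectivity of specialization on fundamental groups \cite[X, 2.4]{SGA1}.

Let $c\in\PP$ be the curve of Proposition \ref{ord}(2), and put $g=\dim V$. Then $B(\widetilde C)$ is ordinary of dimension $g-3$, and the three branches add $2$ to the dimension of $H^1(-,\F_p)$. So $\dim V_c=g-1$. Let $G_c\subset G_0$ be the image of the Galois group of the fraction field of the strict henselization of $\PP$ at $c$. It fixes the hyperplane $V_c$ pointwise, so it suffices to show $G_c\neq1$.

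Let $\mathcal H$ be the space of pairs $(s,\xi)\in\PP\times\Hilb^2(S)$ with $s\in I_\xi^2$. As $r$ is large, it is a projective bundle over $\Hilb^2(S)$. Choose coordinates at the triple point such that $y=0$ is tangent to a branch. Then $(c,\xi_0)\in\mathcal H$ for $I_{\xi_0}=(y,x^2)$. Let $\kappa'$ be the fraction field of the strict henselization of $\mathcal H$ at this point, and let $C'$ be the corresponding curve over $\kappa'$. It is geometrically integral, since it specializes to $c$. It has nodes at the two points of $\xi$.

The double cover of $\Hilb^2(S)$ that orders the points is smooth over $\overline k$ and has a single point over $\xi_0$. So the Galois group of $\kappa'$ exchanges the two nodes.

Over $\overline{\kappa'}$, the kernel of the map from $H^1(C',\F_p)$ to the cohomology of the normalization is a direct sum over the singular points, to which each node contributes a line. It injects into $H^1(C',\F_p)/H^1(S,\F_p)$, because $H^1(S,\F_p)=H^1(A,\F_p)$ injects into the cohomology of the normalization by Section \ref{var}. The Galois action on this quotient is therefore nontrivial. Under cospecialization it is induced by a decomposition subgroup of $G_c$. Hence $G_c\neq1$.
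\end{proof}

\begin{lem}\label{group}
Let $G_0\subset\operatorname{GL}(V)$ be an irreducible group containing a pseudo-reflection, and let $h$ normalize $G_0$. Then some element of $hG_0$ has no nonzero fixed vector.
\end{lem}

\begin{proof}
Let $R$ be the subgroup generated by all pseudo-reflections in $G_0$. It is normalized by $G_0$ and by $h$. By Clifford's theorem, $V$ is a direct sum of nontrivial irreducible $R$-modules. Each pseudo-reflection acts trivially on all summands but one. So the summands are pairwise non-isomorphic, $R$ is the product of its images on them, and $h$ permutes them. We shall find the element in $hR$. Treating each $h$-orbit separately, we may assume that $V$ is irreducible under the group generated by $R$ and $h$.

Choose $h$ in its coset with $\Fix(h)$ of minimal dimension, and suppose that $I=(h-1)V$ is not $V$. Put
\[\mathcal S=\{h'\in hR:(h'-1)V=I\},\qquad U=\sum_{h'\in\mathcal S}\Fix(h')\neq0.\]
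Let $T(v)=v+\delta^*(v)\delta$ be a pseudo-reflection in $R$ with $\delta^*(U)\neq0$. We claim that $\delta\in I\cap U$.

Choose $h'\in\mathcal S$ and $x\in\Fix(h')$ with $\delta^*(x)\neq0$. If $\delta\notin I$, then $\Fix(Th')=\Fix(h')\cap\ker\delta^*$, contradicting minimality. So $\delta=y-h'y$ for some $y$. Adding a multiple of $x$ to $y$, we may assume $\delta^*(h'y)=1$. Then $Th'y=y$. Moreover $(Th'-1)V\subset I$, with equality by minimality. Thus $Th'\in\mathcal S$ and $y\in U$. The conjugate $h'T$ also lies in $\mathcal S$, since $h'I=I$, and it fixes $h'y$. So $h'y\in U$, and the claim follows.

By the claim, $U$ is $R$-stable. If $h'=hg$ lies in $\mathcal S$ and fixes $x$, then $h^{-1}x=gx\in U$. So $U$ is also $h$-stable, and $U=V$. The claim now gives $(T-1)V\subset I$ for every pseudo-reflection $T\in R$. Then $R$ acts trivially on $V/I\neq0$, which is impossible.
\end{proof}

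\begin{proof}[Proof of Proposition \ref{good} for $\ell=p$]
We return to the finite field $k$, with $r$ as above. On the open subset of $|rM|$ where $C_t$ is smooth and $B(C_t)$ is ordinary, $V$ is the fibre of a local system defined over $k$. Its stalk at $t$ is $\Hom(B(C_t)[p](\overline k),\F_p)$.

By Bertini's theorem, the lines with geometric monodromy group $G_0$ contain a dense open subset of the Grassmannian. Take such a line over a finite extension, which we rename $k$. For large $d$, the Frobenius elements at its $k_d$-points fill, up to conjugacy, a coset $hG_0$ with $h$ normalizing $G_0$. By Proposition \ref{irr} and Lemmas \ref{refl} and \ref{group}, one of them has no nonzero fixed vector. For the corresponding $t$, the abelian variety $B(C_t)$ is ordinary and has no $k_d$-point of order $p$. So the pencil is $p$-good.
\end{proof}

\end{document}
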